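# Lead Times Need Not Cause a Curse of Dimensionality: Near-Optimal Scheduling of Generation with Storage and of Lost-Sales Inventory

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cheap generators must be scheduled long before renewable output is known, and storage and fast generators absorb the errors made in the meantime. With a lead time of $\ell$ slots, the resulting control problem has an $\ell$-dimensional state. Must a good policy keep track of all of it? Can a nearly optimal policy be computed in polynomial time? We answer both questions for IID prediction errors. Every policy can be replaced by one whose schedule changes only $O(1/\varepsilon^2)$ times per lead time, at the price of a factor $1+\varepsilon$ in cost and in storage capacity. The bound does not depend on the lead time, error distribution, storage capacity, efficiency or prices. It gives an approximation scheme for the joint control of scheduled generation, fast generation and lossy storage, with running time polynomial in the lead time and in the magnitudes of the data. It gives the same, with no extra capacity, for the classical lost-sales inventory problem with lead times, for which the best general guarantee known to us was a factor of 2. Finally, we extend the storage result to several scheduling timescales.

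## 1. Introduction

The cheapest conventional generators are also the slowest. Their output is committed hours or a day before delivery, when wind and solar output is still uncertain. The errors that accumulate during this lead time must be absorbed by storage, by expensive fast generation, or by curtailment.

Su and El Gamal (2011) showed that a greedy rule is the optimal real-time policy for storage on a single bus. To quantify the benefits of storage, they treated each timescale as a separate system driven by IID prediction errors, with the slower resources supplying the forecast plus a constant offset. This leaves out the feedback between timescales. An operator whose storage is running low should schedule more slow generation, and the right amount depends on everything already scheduled. For a lead time of $\ell$ slots, dynamic programming therefore takes time exponential in $\ell$. A day-ahead market with ten-minute slots has $\ell=144$.

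The same obstacle arises in the lost-sales inventory problem of Karlin and Scarf (1958), a standard example of the curse of dimensionality in operations research (Zipkin 2008). There, orders take the place of scheduled generation and lost demand takes the place of fast generation.

This paper asks whether the obstacle is real. How finely must generation be scheduled? How much of the schedule must a policy remember? How close to the joint optimum can a polynomial-time algorithm come? We keep the single bus and the IID errors, use linear costs, and impose no power or ramping limits. We find that, for any fixed relative accuracy, the effective dimension of the problem is a constant.

The paper proceeds as follows.

- In Section 2, we formulate the scheduling problem and show that schedules with $O(1/\varepsilon^2)$ constant blocks per lead time are nearly optimal (Theorem 1). The proof runs an arbitrary policy on a randomly slowed clock and averages over the clock.
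- In Section 3, we obtain approximation schemes for the storage problem (Theorem 2 and Corollary 1) and for the lost-sales problem (Theorem 3).
- In Section 4, we allow several classes of generators with different lead times (Theorem 4).

The closest work on storage is by Bejan et al. (2012), who study a rule that steers storage toward a fixed level, and Gast et al. (2014), who give lower bounds, a policy that is optimal for large storage, and heuristics for small storage. Qin et al. (2012) treat sequential purchases for one delivery interval.

For lost sales, Levi et al. (2008) give a 2-approximation. Base-stock policies are asymptotically optimal as the shortage penalty grows with the lead time fixed (Huh et al. 2009). Constant-order policies are asymptotically optimal as the lead time grows with the penalty fixed (Goldberg et al. 2016, Xin and Goldberg 2016). Xin (2021) and van Jaarsveld and Arts (2024) study policies that perform well in both limits. These limits do not give a $1+\varepsilon$ guarantee when the penalty and the lead time are both large. The approximation schemes of Chen et al. (2014) and Halman and Nannicini (2019) require a state of fixed dimension, and the cutting-plane bound of Leclère (2026) is exponential in that dimension. The methods of Zhang and Jaillet (2025) and Cetin et al. (2025) avoid dependence on dimension. Their errors, however, are additive on a normalized scale, which can be far larger than the optimal cost here. To our knowledge, no polynomial-time $1+\varepsilon$ guarantee covering all lead times and cost ratios was known for either problem.

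Two ingredients of our proof are borrowed. Averaging a policy and applying Jensen's inequality is a standard device, used for lost sales by Xin and Goldberg (2016). Holding a control constant on blocks is known in predictive control as move blocking (Cagienard et al. 2007). The random clock, and the uniform error bound it gives, appear to be new.

## 2. Single-bus power system with scheduled generation

Time is divided into slots $t=1,2,\ldots$. The system has the following components.

- The *net generation* $\Delta_t$ is renewable output minus the load that remains to be served. It is IID and integrable, with mean $\mu$. Let $\mathcal F_t=\sigma(\Delta_1,\ldots,\Delta_t)$, which is trivial for $t\le0$.
- The *scheduled generation*, or *order*, $q_t\ge0$ has price $c_1>0$ and lead time $\ell\ge1$. That is, $q_t$ is $\mathcal F_{t-\ell}$-measurable.
- The *fast generation* $g_t\ge0$ has price $c_0>c_1$ and is chosen after $\Delta_t$ is observed.
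- The *storage* has round-trip efficiency $\alpha\in(0,1]$. We measure its contents $x_t\in[0,S]$ at the end of slot $t$ in deliverable energy. Charging $C_t$ and discharging $D_t$ change the contents by $d_t=x_t-x_{t-1}=\alpha C_t-D_t$.

Surplus power may be curtailed. Let the *waste* $y_t$ be the curtailed energy plus the conversion loss $(1-\alpha)C_t$, and put $\kappa=1/\alpha-1$. The physical constraints are then equivalent to

$$
d_t=\Delta_t+q_t+g_t-y_t,\qquad y_t\ge\kappa d_t^+,\qquad x_0=0,\qquad 0\le x_t\le S. \tag{1}
$$

Indeed, any solution of (1) is realized by charging $d_t^+/\alpha$, discharging $d_t^-$ and curtailing $y_t-\kappa d_t^+$. A *policy with capacity $S$* is a tuple $(q,g,y,x)$ of nonnegative, integrable, adapted processes that satisfies (1) and respects the lead time. The first $\ell$ orders are deterministic. A system with nothing on order can idle for $\ell$ slots and then start such a policy.

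For finite $S$, summing (1) shows that the long-run cost of generation is $-c_1\mu$ plus the average of $pg_t+cy_t$, where $p=c_0-c_1$ and $c=c_1$. The first term cannot be controlled, so we drop it. When $\mu\le0$, this only makes a relative guarantee stronger.

**Stochastic program I:** *Minimizing the balancing cost.*

$$
\text{minimize}\quad J=\limsup_{T\to\infty}\frac1T\sum_{t=1}^T\mathsf E[pg_t+cy_t]\quad\text{over policies with capacity }S.
$$

We denote the infimum by $J^*(S)$.

A policy is a *$B$-block policy* if $q_t$ is constant on each block $I_b=\{bB+1,\ldots,(b+1)B\}$, $b\ge0$. Its real-time decisions may still change in every slot. Such a policy has at most $\lceil\ell/B\rceil+1$ block orders outstanding.

For nonnegative processes, write $a\preceq a'$ if there is a constant $T_0$ such that

$$
\sum_{t=1}^T\mathsf Ea_t\le\sum_{t=1}^{T+T_0}\mathsf Ea'_t+T_0\quad\text{for all }T.
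$$

This relation is transitive and is preserved by nonnegative linear combinations. It implies the corresponding inequality between upper long-run averages.

**Theorem 1.** *Let $0<\varepsilon\le1$. There is an explicit integer $B\in[1,\ell]$, depending only on $\ell$ and $\varepsilon$, with $\ell/B\le6400/\varepsilon^2$ and the following property. For every input distribution, every efficiency, and every policy with capacity $S$, there is a $B$-block policy with capacity $(1+\varepsilon)S$ such that*

$$
g'\preceq(1+\varepsilon)g,\qquad y'\preceq(1+\varepsilon)y,\qquad x'\preceq(1+\varepsilon)x.
$$

*If $\kappa=0$, $\Delta_t\le0$ and $y\equiv0$, then also $y'\equiv0$.*

The three bounds hold simultaneously, so the theorem applies to all prices at once. It also applies when the optimal cost is extremely small and is driven by rare events.

To form a block order, we must know the orders of the whole block slightly earlier than the original policy does. Simply delaying the policy would fail, since a single error can be comparable to $S$ and must be absorbed at once. Instead, we let many copies of the policy run on slowed clocks. Each copy ignores the input while it is paused, and the other copies absorb that input.

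If $\ell<6400/\varepsilon^2$, we take $B=1$ and there is nothing to prove. Otherwise, set

$$
R=\lfloor\ell/2\rfloor,\quad W=\lfloor\varepsilon R/20\rfloor,\quad B=\lfloor\varepsilon W/20\rfloor,\quad L=R+4W,\quad\lambda=L/R. \tag{2}
$$

Using $\lfloor a\rfloor\ge a/2$ for $a\ge1$, we get $B\ge\varepsilon^2\ell/6400$. We also have $B\le W\le R$, $R+2W\le\ell$, $\lambda\le1+\varepsilon/5$ and $B/W\le\varepsilon/20$.

### 2.1. Slowing the clock

The *clock* consists of the following variables, independent of each other and of the input.

- The phase $\phi$ is uniform on $\{0,\ldots,L-1\}$, and the offset $\psi$ is uniform on $\{0,\ldots,R-1\}$.
- For each $i\in\mathbb Z$, the *jitter* $U_i$ is a sum of two independent uniform variables on $\{0,\ldots,W-1\}$. Its probability mass function is denoted by $f$.

Write each *virtual slot* $n\in\mathbb Z$ as $n=\psi+iR+r$ with $1\le r\le R$, and say that it belongs to *run* $i$. Its nominal time $\sigma(n)$ and execution time $\tau(n)$ are

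$$
\sigma(n)=\phi+(i+2)L+r,\qquad\tau(n)=\sigma(n)+U_i.
$$

Consecutive runs are separated by $4W+U_{i+1}-U_i\ge2B$ idle slots. Thus $\tau$ is increasing. Also, $\tau(n)\ge\sigma(n)\ge L+n$ for $n\ge1$.

Extend $\Delta$ to an IID sequence on $\mathbb Z$, without changing $\mathcal F_t$. Run the given policy on the input $\xi_n=\Delta_{\tau(n)}$, $n\ge1$, and denote its variables by $q_n,g_n,y_n,x_n$. For $n\le0$, put $q_n=x_n=0$, $g_n=\xi_n^-$ and $y_n=\xi_n^+$. Given the clock, $\xi$ is IID with the law of $\Delta$. Hence, for $n\ge1$, these variables have the same conditional law as those of the original policy.

For $z\in\{q,g,y,d\}$, define

$$
\tilde z_t=\lambda\,\mathsf E\Big[\sum_n1_{\{\tau(n)=t\}}z_n\,\Big|\,\Delta\Big],\qquad
\tilde x_t=\lambda\,\mathsf E[x_{n(t)}\mid\Delta],
$$

where $n(t)=\max\{n:\tau(n)\le t\}$. These expectations average over the clock only. We call the result the *dilated policy*.

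**Lemma 1.** *The dilated policy has lead time $\ell+2B$ and capacity $\lambda S$. It satisfies $\tilde z\preceq\lambda z$ for $z\in\{q,g,y\}$, and $\tilde x\preceq\lambda^2x$.*

*Proof.* Fix a slot $t$, a position $r$ and a jitter value. Exactly one pair $(\phi,i)$ places position $r$ of run $i$ in slot $t$. Since the jitters are identically distributed, slot $t$ is used with probability $R/L=1/\lambda$. Averaging the virtual balance equation therefore gives

$$
\tilde x_t-\tilde x_{t-1}=\tilde d_t=\Delta_t+\tilde q_t+\tilde g_t-\tilde y_t .
$$

Jensen's inequality gives $\tilde y_t\ge\kappa\tilde d_t^+$. Clearly $\tilde x_0=0$ and $0\le\tilde x_t\le\lambda S$.

For a fixed clock, the quantities being averaged at time $t$ depend only on $\Delta_1,\ldots,\Delta_t$. The order $q_n$ depends only on $\xi_1,\ldots,\xi_{n-\ell}$. Since $R\le\ell$, the virtual slots $n-\ell$ and $n$ lie in different runs, so $\tau(n-\ell)\le\tau(n)-\ell-2B$. This proves the claim about the lead time.

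Each virtual slot $n\ge1$ is executed once, at a time at least $n$. Only boundedly many slots $n\le0$ are executed at positive times. Hence $\tilde z\preceq\lambda z$. Finally, $x_n$ is held for $\tau(n+1)-\tau(n)$ slots. This duration has mean $1+4W/R=\lambda$, because $n$ ends a run with probability $1/R$. Hence $\tilde x\preceq\lambda^2x$. ∎

### 2.2. Smoothness of the dilated policy

The jitter has a second effect. Seen from one lead time away, every variable of the dilated policy is a convolution with $f$.

**Lemma 2.** *For $z\in\{q,g,y,d\}$, $t\ge1$ and $s\le t-\ell$,*

$$
\mathsf E[\tilde z_t\mid\mathcal F_s]=\lambda\,\mathsf E\Big[\sum_nf(t-\sigma(n))\,z_n\,\Big|\,\mathcal F_s\Big].
$$

*Proof.* Fix $\phi$, $\psi$ and a virtual slot $n$ with $f(t-\sigma(n))>0$. No other virtual slot can be executed at time $t$. Let $i$ be the run of $n$.

Whatever the jitters are, all slots of run $i$ are later than $\sigma(n)-R\ge t-2W-R\ge s$. They are also later than all slots of earlier runs. Thus, given the clock, the inputs of run $i$ are IID and independent of $\mathcal F_s$ and of the inputs of earlier runs. It follows that the joint law of $(\Delta_1,\ldots,\Delta_s)$ and $(\xi_m)_{m\le n}$, given the clock, does not depend on $U_i$.

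Therefore $z_n$ and $U_i$ are independent given $\phi$, $\psi$ and $\mathcal F_s$. In the definition of $\tilde z_t$, we may then replace the indicator of $\{U_i=t-\sigma(n)\}$ by its probability. ∎

An order is known in advance, so it equals its own forecast. By (1), it is determined by the forecasts of storage flow, fast generation and waste. Lemma 2 shows that these vary little over a block, which lets us flatten the orders and charge each part of the error to the resource that caused it. This step, which completes the proof of Theorem 1, is carried out in Appendix A.

## 3. Computing near-optimal policies

A block policy has a state of bounded dimension, so the best one can be approximated by dynamic programming on a grid. In this section, $N\ge2$ is an integer and $0<\varepsilon\le1$. We assume that:

- the lead time satisfies $\ell\le N$;
- the input $\Delta_t$ takes integer values in $[-N,N]$, with rational probabilities;
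- at least two of these values have probability at least $1/N$.

Running times are stated up to a factor polynomial in the bit length of the data.

### 3.1. Minimizing the balancing cost

**Theorem 2.** *Suppose that $S,\alpha,p,c$ are ratios of integers in $\{1,\ldots,N\}$. In time $(N/\varepsilon)^{O(1/\varepsilon^2)}$, one can compute a policy with capacity $(1+\varepsilon)S$ and cost at most $(1+\varepsilon)J^*(S)$.*

The proof is in Appendix B. The exponent contains neither the lead time nor the prices. The extra storage can be avoided if the error is measured against the cost $J^*(0)$ of having no storage.

**Corollary 1.** *Within the same time bound, one can compute a policy with capacity $S$ and cost at most $J^*(S)+\varepsilon J^*(0)$.*

*Proof.* We may assume that $1/\varepsilon$ is an integer. The constraints (1) are convex. Averaging policies with capacities $S$ and $0$ therefore gives

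$$
(1+\varepsilon)J^*\big(S/(1+\varepsilon)\big)\le J^*(S)+\varepsilon J^*(0).
$$

Apply Theorem 2 with capacity $S/(1+\varepsilon)$. ∎

### 3.2. Lost-sales inventory

Now let $D_t=-\Delta_t\ge0$ denote demand. Stock is unlimited and cannot be discarded. Each unit held at the end of a slot costs $h>0$, and each unit of unmet demand is lost at cost $p>0$. Our $\ell$ corresponds to a lead time of $\ell-1$ in the usual inventory convention.

**Stochastic program II:** *Lost-sales inventory control.*

$$
\begin{aligned}
\text{minimize}\quad&\limsup_{T\to\infty}\frac1T\sum_{t=1}^T\mathsf E[hx_t+pg_t]\\
\text{subject to}\quad&x_t=(x_{t-1}+q_t-D_t)^+,\qquad g_t=(D_t-x_{t-1}-q_t)^+,\\
&x_0=0,\qquad q_t\ge0\text{ is }\mathcal F_{t-\ell}\text{-measurable}.
\end{aligned}
$$

**Theorem 3.** *Suppose that $h$ and $p$ are rational and $p\ge h/N$. In time $(N/\varepsilon)^{O(1/\varepsilon^2)}$, one can compute a policy for stochastic program II whose cost is at most $1+\varepsilon$ times the optimal cost.*

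The proof is in Appendix B. No extra resources are used here. The ratio $p/h$ may be arbitrarily large, and it affects the running time only through its bit length. The policy is a table indexed by the position within the current block, the stock on hand, and $O(1/\varepsilon^2)$ outstanding block orders.

## 4. Several lead times

Power systems schedule generation in several markets, for example a day, an hour and a few minutes ahead. Consider $k\ge2$ classes of orders $q^1,\ldots,q^k$ with lead times $1\le\ell_1<\cdots<\ell_k$ and prices $c_1>\cdots>c_k>0$, all below $c_0$. Constraint (1) holds with $q=\sum_jq^j$. The balancing cost is now the upper long-run average of

$$
\mathsf E\Big[(c_0-c_k)g_t+\sum_{j<k}(c_j-c_k)q^j_t+c_ky_t\Big].
$$

**Theorem 4.** *Let $0<\varepsilon\le1$. There are explicit integers $B_j\in[1,\ell_j]$ with $\ell_j/B_j\le6400k^2/\varepsilon^2$ and the following property. For every policy with capacity $S$, there is a policy with capacity $(1+\varepsilon)S$ in which class $j$ is constant on blocks of length $B_j$, and*

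$$
g'\preceq(1+\varepsilon)g,\qquad q'^{\,j}\preceq(1+\varepsilon)q^j\ \ (j<k),\qquad y'\preceq(1+\varepsilon)y+\varepsilon\sum_{j<k}q^j.
$$

*Consequently, Theorem 2 holds for this model in time $(N/\varepsilon)^{O(k^3(1+\theta)^2/\varepsilon^2)}$, where $\theta=c_k/(c_{k-1}-c_k)$. Here $\ell_k\le N$, and the coefficients of the cost are assumed to be ratios of integers in $\{1,\ldots,N\}$.*

The proof is in Appendix C. Each market needs a resolution proportional only to its own lead time, however far apart the timescales are.

## 5. Conclusion

We studied the joint control of scheduled generation, fast generation and storage under IID errors. The main conclusions are these.

- A schedule needs only $O(1/\varepsilon^2)$ blocks per lead time, whatever the error distribution, storage size, efficiency and prices.
- For fixed $\varepsilon$, the joint optimum can be approached in time polynomial in the lead time and the magnitudes of the data.
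- The lost-sales problem admits such a scheme uniformly over lead times and shortage penalties.

The constants are large, so these are results about structure and complexity rather than practical algorithms. Several questions remain. Can the running time be made polynomial in $1/\varepsilon$? Does Theorem 1 survive correlated errors or evolving forecasts, whose law changes when the clock is slowed? Is there an analogue for the loss of load probability, which is not a convex cost?

## Appendix A. Proof of Theorem 1

Consider the dilated policy, with the parameters (2). Put $\beta=B/W$ and $\mathcal G_b=\mathcal F_{(b-1)B-\ell}$. For $t\in I_b$ and $z\in\{g,y,d\}$, let $\hat z_t=\mathsf E[\tilde z_t\mid\mathcal G_b]$. By Lemma 1, $\tilde q_t$ is $\mathcal G_b$-measurable. Conditioning the balance equation gives

$$
\tilde q_t=\hat d_t-\hat g_t+\hat y_t-\mu,\qquad t\in I_b. \tag{3}
$$

Let $o^z_b=\max_{I_b}\hat z-\min_{I_b}\hat z$. We also regard $o^z$ as a process, equal to $o_b^z$ on $I_b$.

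**Step 1: Bounding the oscillations.** Let $\nabla f(u)=f(u+1)-f(u)$. This function equals $1/W^2$ on $W$ consecutive integers, equals $-1/W^2$ on the next $W$, and vanishes elsewhere. Thus

$$
\sum_u|\nabla f(u)|=\frac2W,\qquad\sum_u|\nabla f(u+1)-\nabla f(u)|=\frac4{W^2}. \tag{4}
$$

For $t,t+1\in I_b$, Lemma 2 gives

$$
\hat z_{t+1}-\hat z_t=\lambda\,\mathsf E\Big[\sum_n\nabla f(t-\sigma(n))\,z_n\,\Big|\,\mathcal G_b\Big]. \tag{5}
$$

The oscillation $o_b^z$ is at most the sum of the absolute values of these increments, and it is counted in $B$ slots. Take expectations and sum over blocks. The conditional law of $z_n$ does not depend on the clock, so (4) gives $o^z\preceq2\lambda\beta|z|$. The terms with $n\le0$ contribute only a constant.

Since $\sum_{n=1}^Td_n=x_T\ge0$, we also have

$$
\kappa\sum_{n=1}^T|d_n|\le2\kappa\sum_{n=1}^Td_n^+\le2\sum_{n=1}^Ty_n. \tag{6}
$$

Therefore

$$
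o^g\preceq2\lambda\beta g,\qquad o^y\preceq2\lambda\beta y,\qquad\kappa o^d\preceq4\lambda\beta y. \tag{7}
$$

For $z=d$, summation by parts turns (5) into

$$
\hat d_{t+1}-\hat d_t=\lambda\,\mathsf E\Big[\sum_na_{t,n}x_n\,\Big|\,\mathcal G_b\Big],\qquad a_{t,n}=\nabla f(t-\sigma(n))-\nabla f(t-\sigma(n+1)).
$$

Since $\sigma$ is increasing, (4) gives $\sum_n|a_{t,n}|\le4/W^2$.

For fixed $n$, the sum $\sum_t|a_{t,n}|$ is at most $4/W^2$ unless $n$ ends a run, in which case it is at most $4/W$. The latter event has probability $1/R\le1/W$. Hence $\mathsf E\sum_t|a_{t,n}|\le8/W^2$. These two bounds give, respectively,

$$
Bo_b^d\le4\lambda\beta^2S,\qquad Bo^d\preceq8\lambda\beta^2x. \tag{8}
$$

**Step 2: Flattening the orders.** Let $m_b=\min_{I_b}\tilde q+o_b^y\ge0$. By (3), the oscillation of $\tilde q$ on $I_b$ is at most $o_b^d+o_b^g+o_b^y$. Thus $-o_b^y\le\tilde q_t-m_b\le o_b^d+o_b^g$ on $I_b$. Define

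$$
w_t=(m_b-\tilde q_t)^+,\qquad u_t=\min\{(\tilde q_t-m_b)^+,o_b^d\},\qquad v_t=(\tilde q_t-m_b)^+-u_t.
$$

These quantities are nonnegative and $\mathcal G_b$-measurable, and they satisfy

$$
\tilde q_t=m_b+u_t+v_t-w_t,\qquad u_t\le o_b^d,\qquad v_t\le o_b^g,\qquad w_t\le o_b^y.
$$

We supply $v_t$ by fast generation and waste $w_t$. The total $e_b=\sum_{t\in I_b}u_t\le Bo_b^d$ is delivered one block early and stored. Explicitly, for $t\in I_b$, set

$$
\begin{aligned}
q'_t&=m_b+(1+\kappa)e_{b+1}/B,&g'_t&=\tilde g_t+v_t,\\
y'_t&=\tilde y_t+w_t+\kappa e_{b+1}/B,&x'_t&=\tilde x_t+r_t,
\end{aligned}
$$

where

$$
r_t=e_b-\sum_{s=bB+1}^tu_s+\frac{t-bB}{B}\,e_{b+1}\in[0,e_b+e_{b+1}].
$$

Since $\tau(1)>B$, we have $\tilde d=0$ on $I_0$. Hence $e_0=0$, and we put $r_0=0$. At the end of block $b$, $r_t=e_{b+1}$. It follows that $r_t-r_{t-1}=e_{b+1}/B-u_t$ in every slot of $I_b$. Therefore

$$
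d'_t=\tilde d_t+e_{b+1}/B-u_t=\Delta_t+q'_t+g'_t-y'_t,
$$

$$
\kappa(d'_t)^+\le\kappa\tilde d_t^++\kappa e_{b+1}/B\le y'_t.
$$

The order $q'_t$ is constant on $I_b$. It and all the added terms are measurable with respect to $\mathcal G_{b+1}=\mathcal F_{bB-\ell}$. Thus we have a $B$-block policy with lead time $\ell$.

**Step 3: Bounding the costs.** By Lemma 1, (7) and (8),

$$
g'\preceq\lambda(1+2\beta)g,\qquad y'\preceq\lambda(1+6\beta)y,\qquad x'\preceq(\lambda^2+16\lambda\beta^2)x,
$$

and $x'_t\le\lambda(1+8\beta^2)S$. Since $\lambda\le1+\varepsilon/5$ and $\beta\le\varepsilon/20$, all four factors are at most $1+\varepsilon$.

If $\kappa=0$, $\Delta_t\le0$ and $y\equiv0$, then $y_n=0$ for every $n\in\mathbb Z$. Hence $\tilde y$, $o^y$ and $w$ vanish, and $y'\equiv0$. ∎

## Appendix B. Proofs for the approximation schemes

We use the following standard result (Puterman 1994, Chapter 9). A Markov decision process with finitely many states and actions has a stationary policy that minimizes the long-run average cost from every initial state, among all history-dependent policies. Such a policy and its cost can be obtained from a linear program of size polynomial in the size of the process.

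We first move a block policy onto a grid.

**Lemma 3.** *Suppose that $\Delta_t$ is integer-valued and $1/\gamma$ is a positive integer. Let $a=(1+3\kappa)\gamma$ if $\kappa>0$, and $a=0$ otherwise. Every $B$-block policy can be replaced by one with $q'_t,x'_t\in\gamma\mathbb Z$ such that*

$$
x_t\le x'_t\le x_t+(B+2)\gamma,\qquad\sum_{t\le T}(g'_t-g_t)\le\gamma+aT,\qquad\sum_{t\le T}(y'_t-y_t)\le aT.
$$

*If $\kappa=0$ and $y\equiv0$, then $y'\equiv0$.*

*Proof.* Form the partial sums of the block orders, with one term per block, and round them up to multiples of $\gamma$. Let the new block orders be the increments of the rounded sums. They are nonnegative and are known as early as the old orders. They satisfy $|q'_t-q_t|\le\gamma$ and $0\le\sum_{s\le t}(q'_s-q_s)\le B\gamma$.

In the same way, round the partial sums of $g$ up and those of $y$ down. Define $x'$ by the balance equation. Then $x'_t\in\gamma\mathbb Z$, and $x'_t-x_t$ has the stated bounds. Moreover, $d'_t\le d_t+3\gamma$ and $y'_t\ge(y_t-\gamma)^+$. Adding $a$ to both $g'_t$ and $y'_t$ leaves $x'$ unchanged and restores $y'_t\ge\kappa(d'_t)^+$. ∎

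Our assumption on the input implies that

$$
\mathsf E|\Delta_t+Z|\ge1/N\quad\text{for every }\mathcal F_{t-1}\text{-measurable }Z. \tag{9}
$$

**Proof of Theorem 2.** Suppose first that $\kappa>0$, so that $1/N\le\kappa\le N$. By (1), $|\Delta_t+q_t|\le|d_t|+g_t+y_t$. Combining this with (6) and (9) gives

$$
J^*(S)\ge\frac{\min\{p,c\}}{N(1+2/\kappa)}\ge\frac1{3N^3}.
$$

Let $B$ be given by Theorem 1 with accuracy $\varepsilon/3$. We can choose an integer $1/\gamma\le(N/\varepsilon)^{O(1)}$ such that

$$
(B+2)\gamma\le\varepsilon S/3,\qquad(p+c)a\le\varepsilon J^*(S)/3.
$$

If $\kappa=0$, the second inequality holds automatically.

Let $S'=(1+\varepsilon)S$. By Theorem 1 and Lemma 3, the infimum cost of $B$-block policies with capacity $S'$ and $q_t,x_t\in\gamma\mathbb Z$ is at most $(1+\varepsilon)J^*(S)$.

Let $q_{\max}$ be $(1+\kappa)S'+N$, rounded up to the grid. Any larger order can be reduced to $q_{\max}$, with the waste reduced by the same amount. Indeed, the remaining waste is

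$$
q_{\max}+\Delta_t+g_t-d_t\ge(1+\kappa)S'-d_t\ge\kappa d_t^+.
$$

The best remaining policy is found from a finite Markov decision process.

- The state in slot $t$ consists of $t\bmod B$, $x_{t-1}$, $\Delta_t$ and the outstanding block orders.
- The action chooses $x_t\in[0,S']\cap\gamma\mathbb Z$. If a block starts in slot $t+\ell$, it also chooses that block's order in $[0,q_{\max}]\cap\gamma\mathbb Z$.
- The cost is $pg_t+cy_t$, evaluated at the smallest feasible values $y_t=\max\{\kappa d_t^+,q_t+\Delta_t-d_t\}$ and $g_t=y_t+d_t-q_t-\Delta_t$.

The state has $O(1/\varepsilon^2)$ coordinates, each taking $(N/\varepsilon)^{O(1)}$ values. Solve this process and choose the best initial orders. ∎

**Proof of Theorem 3.** Let $J^*$ denote the optimal lost-sales cost. Since $x_t+g_t=|x_{t-1}+q_t-D_t|$, (9) gives $J^*\ge\min\{h,p\}/N\ge h/N^2$.

We first bound the stock, in the spirit of Morton (1969). Take any lost-sales policy. Let $A_t$ and $V_t$ be its cumulative deliveries and sales, with $V_t=0$ for $t\le0$. Put

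$$
A'_t=\min\{A_t,\,V_{t-\ell}+\ell N\}.
$$

This process is nondecreasing and $\mathcal F_{t-\ell}$-measurable. Sales in each slot lie in $[0,N]$, so $x'_t=A'_t-V_t$ satisfies $0\le x'_t\le\min\{x_t,\ell N\}$. Keeping $g$ unchanged, we obtain a solution of (1) with $\kappa=0$, $y\equiv0$, capacity $\ell N$ and no greater cost.

Apply Theorem 1 with accuracy $\varepsilon/2$. Then apply Lemma 3 with $1/\gamma=\lceil2N^2(B+2)/\varepsilon\rceil$. We obtain a $B$-block policy on the grid with $y\equiv0$ and stock at most $S'=2\ell N+1$. Its cost is at most $1+\varepsilon/2$ times the original cost, plus $\varepsilon J^*/2$. By the balance equation, its orders are at most $S'+N$.

Now keep these orders and use the recursion of stochastic program II. Writing $A$ for their cumulative deliveries, any solution of (1) with $y\equiv0$ satisfies

$$
\sum_{s\le t}g_s\ge\max_{0\le u\le t}\Big(\sum_{s\le u}D_s-A_u\Big).
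$$

The recursion attains equality. It therefore increases neither the cumulative lost sales nor the stock, and the stock stays on the grid.

Under this policy, stock plus outstanding deliveries never exceeds $X=S'+(\ell+B)(S'+N)$. Consider the Markov decision process with the lost-sales recursion and with block orders on the grid, restricted to respect this bound. Its state consists of $t\bmod B$, the stock and the outstanding block orders. The zero order is always allowed, and the process has size $(N/\varepsilon)^{O(1/\varepsilon^2)}$. The original policy was arbitrary, so solving this process and choosing the best initial orders gives cost at most $(1+\varepsilon)J^*$. ∎

## Appendix C. Proof of Theorem 4

Put $\eta=\varepsilon/k$. Call class $j$ *long* if $\ell_j\ge6400/\eta^2$. For a long class, define $R_j,W_j,B_j,\lambda_j$ by (2), using $\ell_j$ and $\eta$. For the other classes, put $B_j=1$. We may assume that class $k$ is long. The product $\Lambda$ of the $\lambda_j$ satisfies $\Lambda\le e^{\varepsilon/5}\le1+0.23\varepsilon$.

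**Step 1: Dilating.** Dilate the policy once for each long class, in increasing order of lead time. Lemma 2 and the cost bounds of Lemma 1 apply to each $q^j$ with the same proofs. Since $\tau(n)-\tau(n-m)\ge m$ for $m\ge0$, no dilation shortens a lead time. The resulting policy has capacity $\Lambda S$, and each long class has lead time at least $\ell_j+2B_j$. Its orders, fast generation and waste are $\preceq\Lambda$ times the original ones.

For a long class $j<k$, let $V^j_t=|q^j_{t+1}-q^j_t|$. At the dilation for class $j$, Lemma 2 with $s=t-\ell_j$, together with (4), gives

$$
V^j_{\rm after}\preceq(2\lambda_j/W_j)\,q^j_{\rm before}.
$$

A later dilation has run length $R\ge W_j$. It replaces the increment $|q^j_{n+1}-q^j_n|$ by $q^j_n+q^j_{n+1}$ only when $n$ ends a run, which has probability $1/R$. Averaging over the clock cannot increase the variation, so

$$
V^j_{\rm after}\preceq\lambda\big(V^j_{\rm before}+(2/R)\,q^j_{\rm before}\big).
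$$

After all dilations, $V^j\preceq(2k\Lambda/W_j)q^j$. From here on, the right-hand sides refer to the original policy.

**Step 2: Flattening class $k$.** Apply Appendix A to the last dilation. Equation (3) gains the term $-\sum_{j<k}\hat q^j_t$. As in (7), the oscillation $o^j$ of $\hat q^j$ satisfies

$$
o^j\preceq2\Lambda(B_k/W_k)q^j\le0.13\varepsilon\,q^j.
$$

Now $v_t\le o^g+\sum_{j<k}o^j$. Supply $\min\{v_t,o^g\}$ by fast generation. Add the block constant $o^j$ to each class $j<k$ to cover the rest, and waste the surplus, which is at most $\sum_{j<k}o^j$.

These additions are known at least $\ell_k+B_k\ge\ell_j+B_j$ slots ahead. They jump only at the ends of the class-$k$ blocks. For a long class $j$, their variation is therefore $\preceq2o^j/B_k\preceq(4\Lambda/W_j)q^j$.

**Step 3: Flattening the other classes.** For each long class $j<k$, replace its orders by their maximum on each block of length $B_j$, and waste the surplus. This respects the lead time, since the orders are known $\ell_j+B_j$ slots ahead. The surplus is at most the oscillation on the block, so it is

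$$
\preceq(2k+4)\Lambda(B_j/W_j)\,q^j\le0.37\varepsilon\,q^j.
$$

Adding the bounds from the three steps gives $q'^{\,j}\preceq(1+\varepsilon)q^j$ for $j<k$, and

$$
g'\preceq\Lambda(1+\eta/10)g,\qquad y'\preceq\Lambda(1+0.3\eta)y+0.5\varepsilon\sum_{j<k}q^j.
$$

The capacity is at most $\Lambda(1+\eta^2/50)S$. This proves the first assertion.

The cost grows by a factor at most $1+(1+\theta)\varepsilon$, because $c_k\le\theta(c_j-c_k)$ for $j<k$. For the algorithm, use accuracy $\varepsilon/(3(1+\theta))$ and repeat the proof of Theorem 2. In Lemma 3, round each class separately, replacing $B$ by $\sum_jB_j$ and $3$ by $k+2$. This changes the cumulative orders of each class by a bounded amount. The lower bound on $J^*(S)$ and the truncation of large orders are unchanged. The state records the position within each of the $k$ block structures and $O(k^3(1+\theta)^2/\varepsilon^2)$ outstanding orders, which gives the stated running time. ∎
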